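# Derived equivalence of K3 surfaces does not preserve rational points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct derived equivalent K3 surfaces $X$ and $Y$ over a number field $K$ such that $X(K)$ is Zariski dense and $Y(K)$ is empty. This answers a question of Hassett and Tschinkel in the negative. The obstruction comes from a Brauer class of order six on $Y$.

## 1. Introduction

Ingalls and Khalid [IK] study a Mukai dual pair of K3 surfaces. They identify the points of one surface with Azumaya algebras on the other, and they obtain a twisted derived equivalence. The basic arithmetic question about Mukai duality is whether a point of one surface also yields a *point* of the other.

**Question** (Hassett–Tschinkel [HT1]). Let $X$ and $Y$ be derived equivalent K3 surfaces over a field. Does the existence, or the density, of rational points on $X$ imply the same for $Y$?

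The best previous results known to me are the following.

* Over finite fields, $X$ and $Y$ have the same number of points (Lieblich–Olsson [LO], Huybrechts).
* Hassett and Tschinkel proved that $X$ and $Y$ have the same index. They also proved that existence of points is a derived invariant over $\mathbb R$, and over $p$-adic fields and $\mathbb C((t))$ under additional hypotheses [HT1, HT2].
* The analogue for *twisted* K3 surfaces is false (Ascher–Dasaratha–Perry–Zhou [ADPZ]).
* The analogues for torsors under abelian varieties and for hyperkähler fourfolds are false (Addington–Antieau–Frei–Honigs [AAFH]).

For K3 surfaces themselves I know of no earlier counterexample over any field.

**Theorem.** *Every number field has a finite extension $K$ over which there are K3 surfaces $X$ and $Y$ with the following properties.*

1. *There is a $K$-linear Fourier–Mukai equivalence $D^b(X)\simeq D^b(Y)$.*
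2. *$X(K)$ is Zariski dense in $X$.*
3. *$Y(K)=\varnothing$.*
4. *$Y$ has a zero-cycle of degree one and has points over every completion of $K$. There is a class in $\operatorname{Br}(Y)[6]$ that is nonzero on every local point at one place, and zero on every local point at all other places.*

The field $K$ is not explicit. The question over $\mathbb Q$ itself, and over $p$-adic fields, is not settled here.

**Outline.** We start with a K3 surface that is its own Mukai dual and has an automorphism of order six with two fixed points $P,Q$. We twist it by a sextic character. At a totally ramified place $v_1$, every local point is close to $P$ or $Q$. A naturally normalized Brauer class has invariant of order three near $P$ and of order two near $Q$, so it never vanishes there. Reciprocity is restored at two other places $v_2,v_3$. We then move the surface in moduli, over a larger field, preserving one obstructed place and erasing the contributions above $v_2$ and $v_3$.

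The use of generalized Jacobians and strong approximation in the last step follows Moret-Bailly [MB]. The relation between fixed points and points on ramified twists is also used in [HT1, HT2].

### Standard inputs

We use class field theory, Chebotarev's theorem, strong approximation for spin groups, and the basic theory of K3 surfaces [H]. The last includes Nikulin's result that symplectic automorphisms of orders $2,3,6$ have $8,6,2$ fixed points. We also use the following two facts.

**(M)** (Mukai [M]; see [HL, Ch. 6] and [H, Chs. 10, 16].) Let $(X,H)$ be a polarized K3 surface of degree $36$ in characteristic zero, and let $\mathbf v=(2,H,9)$, an isotropic Mukai vector. Sheaves with this vector have rank $2$ and Euler characteristic $11$, so Gieseker semistability implies stability. Their moduli space $Y$, if nonempty, is a K3 surface. There is a canonical isometry $H^2(Y)\cong\mathbf v^\perp/\mathbb Z\mathbf v$, compatible with families and automorphisms. A universal sheaf induces a derived equivalence over its field of definition. In a family of such pairs $(X,H)$, the relative moduli space is smooth and projective.

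**(B)** Let $V$ be a smooth geometrically irreducible affine variety of dimension $d\geq1$ in characteristic zero, with a rational point $c$. In a sufficiently large finite-dimensional space of functions vanishing at $c$, a general $(d-1)$-tuple cuts out a smooth geometrically irreducible curve through $c$. A given connected finite étale cover of $\overline V$ remains connected over this curve. This is Bertini's theorem [J, Thm. 6.3], applied to the immersion of $V\setminus\{c\}$ defined by these functions.

## 2. Automorphisms of order two and three

Throughout, $(\ell,n)$ is $(2,8)$ or $(3,6)$, and $G_\ell$ is a group of order $\ell$. A *long cycle* is an $(n-1)$-cycle in $\mathfrak S_n$. Note that $n-1$ is a prime different from $\ell$.

Let $Z$ be a K3 surface over an algebraically closed field of characteristic not $2$ or $3$. Suppose $G_\ell$ acts on $Z$ with exactly $n$ fixed points. Put
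$$\widehat H(Z)=H^2(Z,\mathbb Z_\ell)^{G_\ell}\big/\operatorname{Nm}H^2(Z,\mathbb Z_\ell).$$

**Lemma 2.1.**

1. *The spectral sequence $H^i(G_\ell,H^j(Z,\mathbb Z_\ell))\Rightarrow H^{i+j}_{G_\ell}(Z,\mathbb Z_\ell)$ degenerates, and $H^3_{G_\ell}(Z,\mathbb Z_\ell)=0$.*
2. *$\widehat H(Z)$ has dimension $n-2$ over $\mathbb F_\ell$, and the intersection form on it is nondegenerate.*
3. *Let $\gamma$ be a loop in a complex family of such actions, or an element of the Galois group of a field of definition containing $\mu_\ell$. Its action on $\widehat H(Z)$ is determined by its permutation of the fixed points. This permutation is a long cycle if and only if the action has order divisible by $n-1$. In that case $\widehat H(Z)^\gamma=0$.*

*Proof.* Only the rows $j=0,2,4$ are nonzero. Restriction to a fixed point shows that no differential hits row $0$. The equivariant class of a fixed point shows that none leaves row $4$. So the sequence degenerates.

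The action is free off the fixed points, so $H^i_{G_\ell}(Z)\cong H^i_{G_\ell}(Z^{G_\ell})$ for $i\ge5$. Taking $i=5$ gives $H^3(G_\ell,H^2(Z))=0$. Periodicity of the cohomology of $G_\ell$ then gives (1).

Taking $i=6$ gives a filtration of the permutation module $\mathbb F_\ell^n$ with successive quotients
$$\mathbb F_\ell,\qquad H^4(G_\ell,H^2(Z))\cong\widehat H(Z),\qquad\mathbb F_\ell .$$
This gives the dimension in (2). Nondegeneracy is duality for the Tate cohomology of a unimodular lattice.

The filtration is preserved by $\gamma$, which acts trivially on the outer quotients. A long cycle therefore has characteristic polynomial $1+T+\dots+T^{n-2}$ on $\widehat H(Z)$, whose roots have order $n-1$. Conversely, an element of $\mathfrak S_n$ of order divisible by $n-1$ is a long cycle. ∎

Case (i) of the next lemma is essentially a result of Colliot-Thélène and Skorobogatov [CS].

**Lemma 2.2.** *Let $Y$ be a K3 surface over a finite extension $F$ of $\mathbb Q_p$, where $p>3$. Assume one of the following.*

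(i) *$Y$ has a smooth projective model over $\mathcal O_F$.*

(ii) *There is a totally ramified Galois extension $F'/F$ with group $G_\ell$, and a smooth projective model $\mathcal Y'$ of $Y_{F'}$ to which the Galois action extends. On the special fibre this action has exactly $n$ geometric fixed points, and Frobenius permutes them in a long cycle.*

*Then every class in $\operatorname{Br}(Y)[6]$ vanishes on all zero-cycles of degree zero. In case (ii), $Y(F)\neq\varnothing$.*

*Proof.* In case (i) put $F'=F$ and let $\mathcal Y'$ be the given model. Write $\Pi=\operatorname{Gal}(F'/F)$, let $\kappa$ be the residue field, and let $Z$ be the geometric special fibre. Fix $r\in\{2,3\}$ and use coefficients $\mathbb Z_r(2)$.

A class in $\operatorname{Br}(Y)[6]$ lifts to $H^2(Y,\mu_6)$, and it is evaluated on a zero-cycle by cup product with the cycle class. So it suffices to show that a zero-cycle of degree zero has trivial class in $H^4(Y)$.

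This class extends to some $\xi\in H^4_\Pi(\mathcal Y')$. Indeed, for a closed point of $Y$, take minus the second equivariant Chern class of the structure sheaf of the closure of its preimage in the regular scheme $\mathcal Y'$. Proper base change and the vanishing of $H^3_\Pi(Z)$ give
$$H^4_\Pi(\mathcal Y')=H^4_\Pi(\mathcal Y'_\kappa)\hookrightarrow H^4_\Pi(Z)^{\mathrm{Frob}}.$$

The graded pieces of $H^4_\Pi(Z)$ are $H^4(Z)$, $H^2(\Pi,H^2(Z))$ and $H^4(\Pi,\mathbb Z_r(2))$. The image of $\xi$ in the first is its degree, which is zero. The second piece vanishes unless $|\Pi|=r$. In that case $\mu_r\subset\kappa$, and this piece has no nonzero Frobenius invariants by Lemma 2.1. Hence $\xi$ is pulled back from $H^4_\Pi(\operatorname{Spec}\mathcal O_{F'})$. Its restriction to $Y$ therefore comes from $H^4(F)=0$.

In case (ii), one fixed point is $\kappa$-rational. At each order, its infinitesimal lifts form an affine space over $\kappa$. The group $G_\ell$ has a fixed point on this space because $p\ne\ell$. We obtain an equivariant section of $\mathcal Y'$, and hence a point of $Y(F)$. ∎

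## 3. The initial surface

The pencil
$$(x_0+x_1)(x_1+x_2)(x_2+x_0)=u\,x_0x_1x_2$$
defines one of Beauville's rational elliptic surfaces [Be]. Its singular fibres have types $I_6,I_3,I_2,I_1$, at $u=\infty,0,-1,8$ respectively. Their nodes are defined over $\mathbb Q(\sqrt{-3})$. The six base points give six disjoint sections over $\mathbb Q$, which form a cyclic group. Each component of the fibre of type $I_j$ meets $6/j$ of these sections.

Let $k_0$ be the given number field. Choose a prime $q>7$ unramified in $k_0$, and put
$$k=k_0\left(\sqrt{-3},\ \sqrt{q^2-18q+49},\ \sqrt{q^2-20q+64}\right).$$
Then $q$ is unramified in $k$, so $k(q^{1/6})/k$ is cyclic of degree six.

Let $S\to\mathbb P^1_t$ be the base change of Beauville's surface by
$$u=8+\frac{(t-1)(t-q)}{t}.$$
This double cover is branched at smooth fibres, so $S$ is a K3 surface. The two values of $t$ over any finite value of $u$ have product $q$. The $I_6$ fibres lie at $t=0,\infty$. The $I_1$ fibres lie at $t=1$ and $t=q$; call their nodes $P$ and $Q$. By the choice of $k$, all nodes of singular fibres are $k$-rational.

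Let $\sigma$ be translation by a section of order six. It is symplectic. Put $G=\langle\sigma\rangle=G_2\times G_3$. The fixed points of $G$ are $P$ and $Q$. The other fixed points of $G_3$ are the nodes of the $I_2$ fibres, and the other fixed points of $G_2$ are the nodes of the $I_3$ fibres.

### The polarization

Write $s_i=\sigma^is_0$ for the six sections, $\Sigma=\sum s_i$, and $e$ for the fibre class. Put
$$e'=\Sigma+e,\qquad H=\Sigma+4e,\qquad N=\mathbb Ze\oplus\mathbb Ze'.$$
Then $e^2=e'^2=0$, $e\cdot e'=6$ and $H^2=36$.

Let $\Theta$ and $\Theta'$ be components of the fibres at $0$ and $\infty$. The group $G$ permutes the components of each of these fibres simply transitively. So $e$ and $\Sigma$ are the $G$-norms of $\Theta$ and $s_0$. Pairing with $\Theta$ and $s_0$ shows that $N$ is primitive in $H^2(S_{\mathbb C},\mathbb Z)$.

The class $H$ is positive on every fibre component. It has degree $6$ on a fibre, degree $2$ on each $s_i$, and degree at least $4$ on any other horizontal curve. Thus $H$ is ample, and no irreducible curve of arithmetic genus one has degree at most $2$. By Saint-Donat's criterion, $H$ is very ample.

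### Self-duality

Let $D_1$ be the sum of $s_0,s_2,s_4$ and the component of each $I_2$ fibre that meets them. Put $D_2=\sigma D_1$, so that $\sigma D_2=D_1$. The divisors $D_1$ and $D_2$ meet transversally, exactly in the four nodes of the $I_2$ fibres. We have $D_i^2=2$ and $D_i\cdot e=3$. Hence the line bundles $A_i=\mathcal O(D_i+e)$ satisfy
$$A_1\otimes A_2=\mathcal O(H),\qquad A_i^2=8,\qquad A_1\cdot A_2=10,\qquad\chi(A_i)=6 .$$
On $S\times S$ define
$$\mathcal K=\ker\big((A_1\boxtimes A_2)\oplus(A_2\boxtimes A_1)\longrightarrow\Delta_*\mathcal O(H)\big).$$
This sheaf is flat over both factors. Its fibre over a point $y$ of either factor is
$$\mathcal K_y=\ker(A_1\oplus A_2\to\mathcal O_y),$$
where both components of the map are nonzero. Its Mukai vector is $\mathbf v=(2,H,9)$.

**Lemma 3.1.** *The map $y\mapsto\mathcal K_y$ is a $G$-equivariant isomorphism from $S$ onto its moduli space of stable sheaves with vector $\mathbf v$.*

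*Proof.* The bundles $A_1$ and $A_2$ are nonisomorphic and have the same slope. A rank one subsheaf of $\mathcal K_y$ therefore either has smaller slope or lies in some $A_i\otimes I_y$. In the second case its Euler characteristic is at most $5<11/2$, if its slope is the same. So $\mathcal K_y$ is stable.

The point $y$ is the only point where $\mathcal K_y$ is not locally free. The map is thus an injective morphism of K3 surfaces in characteristic zero, hence an isomorphism. Finally, $\sigma_*\mathcal K_y\cong\mathcal K_{\sigma y}$. ∎

### A class modulo six

Put $\delta=\Theta-\Theta'$, so that $\sum_i\sigma^i\delta=\operatorname{div}(t)$. Put $B=\sum_{i=0}^5 i\,\sigma^i\delta$. In $\operatorname{Pic}S$ we have
$$\sigma B-B=6\delta. \tag{3.1}$$
So $B$ defines a $G$-invariant and Galois invariant element of $H^2(\overline S,\mu_6)$. Moreover,
$$B\cdot y\equiv0\pmod\ell\qquad\text{for all }y\in H^2(\overline S,\mathbb Z_\ell)^{G_\ell}. \tag{3.2}$$
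Indeed, the numbers $d_i=\sigma^i\delta\cdot y$ have period $6/\ell$ and sum to zero over a period. Hence $B\cdot y=\ell\sum_{0\le i<6/\ell}i\,d_i$.

## 4. A family and its monodromy

Embed $S$ in $\mathbb P^{19}\times\mathbb P^1$ by $|H|$ and $|e|$. The group $G$ acts on the first factor, and trivially on the second.

Consider the open part of the Hilbert scheme that parametrizes K3 surfaces with two properties: the first projection is an embedding, and both projections are given by complete linear systems of line bundles without higher cohomology. Let $U_0$ be its connected component through $[S]$. By the deformation theory of K3 surfaces with line bundles, $U_0$ is smooth and its very general member has Picard lattice $N$.

By (M) and Lemma 3.1, the relative moduli space with vector $\mathbf v$ is a family of K3 surfaces over $U_0$. Consider triples $(X,x,b)$, where $X\in U_0$, $x\in X$, and $b\in H^2(\overline Y,\mu_6)$ for the moduli space $Y$ of $X$. These triples form a finite étale cover of the universal surface over $U_0$. Let $U$ be its connected component through
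$$c=(S,P,B).$$
Then $U$ is smooth, quasi-projective and geometrically irreducible. The group $G$ acts on $U$, fixes $c$, and acts compatibly on the two families $\mathcal X,\mathcal Y\to U$.

Let $Z_\ell$ be the connected component of $U^{G_\ell}$ through $c$. It is smooth. The fixed scheme $\Phi_\ell$ of $G_\ell$ in $\mathcal Y|_{Z_\ell}$ is smooth and proper over $Z_\ell$. It is therefore finite étale of degree $n$, and it is split over $c$.

**Proposition 4.1.** *The geometric monodromy group of $\Phi_\ell\to Z_\ell$ contains a long cycle.*

*Proof.* Work over $\mathbb C$. Put $\Lambda=H^2(\mathcal X_c,\mathbb Z)$ and $M=\Lambda^{G_\ell}\cap N^\perp$. By the Lefschetz formula, $M$ has signature $(2,10)$ if $\ell=2$ and $(2,6)$ if $\ell=3$. Let $\operatorname{Spin}(M)$ act on $\Lambda_{\mathbb Q}$, trivially on $M^\perp$.

*Step 1. Every $g\in\operatorname{Spin}(M)(\mathbb Q)$ that preserves $\Lambda$ acts as the monodromy of a loop in $U_0^{G_\ell}$.*

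Let $\mathbb D$ be the component of the period domain of $M$ that contains the period of $S$. It is preserved by $g$, because $\operatorname{Spin}(M)(\mathbb R)$ is connected. Remove the locally finite union of the hyperplanes orthogonal to $(-2)$-vectors of $H^\perp\subset\Lambda$. By the Torelli theorem and surjectivity of the period map, the complement carries a marked family with $H$ ample and with an action of $G_\ell$. Remove also the closed analytic subset where $H$ and $e$ fail the conditions defining $U_0$. What remains is a connected $g$-stable set $\mathbb D^\circ$ containing the period of $S$.

The equivariant embeddings of the fibres in $\mathbb P^{19}\times\mathbb P^1$ by $|H|$ and $|e|$ form a principal bundle over $\mathbb D^\circ$. Its structure group is the centralizer of $G_\ell$ in $\mathrm{PGL}_{20}\times\mathrm{PGL}_2$.

This centralizer is connected. Indeed, $H$ has an invariant divisor that avoids the fixed points. The holomorphic Lefschetz formula then shows that a generator of $G_\ell$ has trace $2$ on $H^0(S,H)$. A matrix commuting with this generator up to a scalar must therefore commute with it, and its centralizer in $\mathrm{GL}_{20}$ is connected.

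The total space of the bundle is thus connected. It maps to $U_0^{G_\ell}$, and it contains two points over $[S]$ whose markings differ by $g$. A path between them gives the loop.

*Step 2. Choice of a subgroup.*

The classes $e,e'$ are $G_\ell$-norms. So for $y\in\Lambda^{G_\ell}\otimes\mathbb Z_\ell$, the vector
$$y-\tfrac16(y\cdot e)\,e'-\tfrac16(y\cdot e')\,e$$
lies in $M\otimes\mathbb Z_\ell$ and has the same image as $y$ in $\widehat H(\mathcal X_c)$. Lift a basis of $\widehat H(\mathcal X_c)$ to $M\otimes\mathbb Z_\ell$. By Lemma 2.1, the lifts span an even unimodular $\mathbb Z_\ell$-lattice $W$ of rank $n-2$. It is an orthogonal summand of $\Lambda\otimes\mathbb Z_\ell$.

Let $\mathcal G$ be the group of elements $g$ as in Step 1 such that

* $g$ acts trivially on $\Lambda$ modulo $6/\ell$, and
* $g$ acts on $\Lambda$ modulo $\ell$ as an element of $\operatorname{Spin}(W)(\mathbb Z_\ell)$.

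By strong approximation, every element of $\operatorname{Spin}(W)(\mathbb Z_\ell)$ occurs here. Since $\operatorname{Spin}(W)$ is smooth over $\mathbb Z_\ell$, the image of $\mathcal G$ on $W/\ell W=\widehat H(\mathcal X_c)$ is one of the finite orthogonal groups $\Omega^\pm_{n-2}(\ell)$.

Since $W\perp H$, Mukai's isometry also embeds $W$ as an orthogonal summand of $H^2(\mathcal Y_c,\mathbb Z_\ell)$, fixed pointwise by $G_\ell$. By (3.2), the projection of $B$ to this summand is divisible by $\ell$. Hence $\mathcal G$ fixes $B$ modulo $6$. By Lemma 2.1(2), we also obtain $\mathcal G$-equivariant isomorphisms
$$\widehat H(\mathcal X_c)\cong W/\ell W\cong\widehat H(\mathcal Y_c). \tag{4.1}$$

*Step 3. The permutation.*

Consider the loops in $U_0^{G_\ell}$ whose monodromy comes from $\mathcal G$. They permute the fixed points on $\mathcal X_c$ through a subgroup of $\mathfrak S_n$. By Lemma 2.1(3), this subgroup surjects onto $\Omega^\pm_{n-2}(\ell)$. The relevant orders are
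$$|\Omega_4^+(3)|=288,\quad|\Omega_4^-(3)|=360,\quad|\Omega_6^+(2)|=20160,\quad|\Omega_6^-(2)|=25920.$$
In each case the only order that divides $n!$ is $n!/2$. So the subgroup contains the alternating group.

Choose such a loop that induces a long cycle fixing $P$. It fixes both $P$ and $B$, so it lifts to a loop in $Z_\ell$. By (4.1) and Lemma 2.1(3), it also induces a long cycle on the fixed points in $\mathcal Y_c$. ∎

Replace $U$ by a $G$-stable affine neighbourhood of $c$. This does not change the monodromy groups. By (B), there are smooth geometrically irreducible closed curves $C_\ell\subset Z_\ell$ through $c$, defined over $k$, over which $\Phi_\ell$ still has a long cycle in its geometric monodromy.

Choose a finite set $T_0$ of finite places, containing those that divide $6q$, outside which all these data spread out. Precisely, we require the following over $\mathcal O_{k,T_0}$.

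* $U$ has a smooth affine $G$-model $\mathcal U$ with fixed section $c$, and $\mathcal Y$ extends to an equivariant smooth projective family of K3 surfaces.
* On the fibre over $c$, the function $t$ extends to a morphism to $\mathbb P^1$, and the $G$-fixed scheme is $P\sqcup Q$.
* $C_\ell$ extends to a smooth closed relative curve $\mathcal C_\ell\subset\mathcal U^{G_\ell}$ with geometrically irreducible fibres.
* The fixed scheme $\Phi_\ell$ is finite étale over $\mathcal C_\ell$, is split over $c$, and has a long cycle in its monodromy over each fibre of $\mathcal C_\ell$.

## 5. Twisting, and the Brauer class

Choose a place $v_1\notin T_0$ that is inert in $k(q^{1/6})$.

**Lemma 5.1.** *There are two further places $v_2,v_3\notin T_0$ and a cyclic extension $k'/k$ with group $G$ such that:*

* *$v_1$ is totally ramified;*
* *for $\ell=2,3$, the inertia and decomposition groups at $v_\ell$ both equal $G_\ell$;*
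* *the places of $T_0$ split completely, and no other place ramifies.*

*Proof.* Write $\mathfrak p_i$ for the prime ideal of $v_i$. Choose $\mathfrak p_2$ in a suitable ray class, so that $\mathfrak p_1\mathfrak p_2=(a_2)$ with $a_2$ a square at all places of $T_0$. Likewise choose $\mathfrak p_3$ so that $\mathfrak p_1\mathfrak p_3=(a_3)$ with $a_3$ a cube at all places of $T_0\cup\{v_2\}$.

We may also require $\mathfrak p_3$ to split in $k(\sqrt{a_2})$. This field is ramified at $v_1$, so it is linearly disjoint from the ray class field just used. Take $k'=k(\sqrt{a_2},\sqrt[3]{a_3})$. ∎

Let $\psi$ be the character of order six attached to $k'/k$ and $\sigma$. Put
$$V=(U\times\operatorname{Spec}k')/G,$$
and let $\mathcal X_V,\mathcal Y_V\to V$ be the correspondingly twisted families. We write $X_s,Y_s$ for their fibres. The first family has a section $x$, and the second is the relative moduli space of the first. The fixed point $c$ gives a point $c\in V(k)$. The surface $Y_c$ is the twist of $S$, and $t$, $P$ and $Q$ descend to it.

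On the moduli stack, the line bundle
$$E\longmapsto\det R\Gamma(E)\otimes(\det Lx^*E)^{-5}$$
has weight $11-10=1$ under scalar automorphisms. So there is a universal sheaf $\mathcal E$ on $\mathcal X_V\times_V\mathcal Y_V$, and it is unique if we require this line bundle to be trivial. Let $\mathcal E_x$ be its derived restriction along $x$, and put
$$z=c_2(\mathcal E_x)\in CH^2(\mathcal Y_V).$$

For the family $\mathcal K$, the normalizing line bundle has class $(6A_1+6A_2-H)-5H=0$. Hence $\mathcal E_x|_{Y_c}$ is a $k$-form of $\mathcal K_P$. In particular, $z$ has degree $A_1\cdot A_2+1=11$ on every fibre.

Let $\pi:\mathcal Y_V\to V$ be the projection. Since $11$ is prime to $6$, cup product with $z$ followed by the trace splits $\mu_6$ off $R\pi_*\mu_6$. Since $R^1\pi_*\mu_6=0$, we obtain
$$H^2(\mathcal Y_V,\mu_6)=H^2(V,\mu_6)\oplus H^0(V,R^2\pi_*\mu_6).$$
The tautological section $b$ of $R^2\pi_*\mu_6$ thus has a unique lift $\tilde\beta$ with $\pi_*(\tilde\beta\cup z)=0$. Let $\beta\in\operatorname{Br}(\mathcal Y_V)[6]$ be its image. For every field-valued point $s$ of $V$,
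$$\beta_s(z_s)=0. \tag{5.1}$$

**Proposition 5.2.** *Up to sign, $\beta_c$ is the class of the cyclic algebra $\alpha=(\psi,q^2t)$.*

*Proof.* The divisor of $t$ on $Y_c$ is the norm of $\delta$ from $k'$. So $\alpha$ is unramified. Its image in $H^1(k,\operatorname{Pic}\overline Y_c)$ is, up to sign, the class of the cocycle $\sigma\mapsto\delta$.

The geometric image of $\tilde\beta_c$ is the divisor class $B$ modulo $6$. By the Kummer sequence, $\beta_c$ is algebraic, and its image in the same group is, up to sign, the class of $\sigma\mapsto(\sigma B-B)/6$. By (3.1), one of the classes $\beta_c\pm\alpha$ is constant, and it is killed by $6$. In view of (5.1) and $\deg z_c=11$, it remains to prove that $\alpha(z_c)=0$.

The equivariant bundle $\mathcal O(D_1)\oplus\mathcal O(D_2)$ descends to a bundle $\mathcal W$ on $Y_c$. Its invariant section $(1,1)$ vanishes on the degree four cycle $\nu$ of nodes of the $I_2$ fibres. The double dual of $\mathcal E_x|_{Y_c}$ is isomorphic to $\mathcal W(e)$ over $\bar k$, and hence over $k$. Therefore
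$$z_c=P+\nu+\epsilon,$$
where $\epsilon=c_1(\mathcal W)\cdot e$ is a cycle of degree six in a smooth fibre $t=t_0\in k^*$.

The two $I_2$ fibres have $t$-coordinates with product $q$. The norm of $q^2t$ along $z_c$ is thus
$$q^2\cdot(q^8\cdot q^2)\cdot(q^2t_0)^6=q^{12}(q^2t_0)^6.$$
This is a sixth power, so $\alpha(z_c)=0$. ∎

Let $L$ be a finite extension of a completion of $k$, and let $s\in V(L)$ satisfy $Y_s(L)\ne\varnothing$. Call $s$

* **neutral** if $\beta$ vanishes at every point of $Y_s(L)$;
* **obstructed** if $\beta$ vanishes at no point of $Y_s(L)$.

Both conditions are open in $V(L)$, because evaluation of $\beta$ is locally constant and $\pi$ is smooth and proper. If $\beta_s$ vanishes on zero-cycles of degree zero, then (5.1) gives $11\beta(y)=0$ for all $y\in Y_s(L)$, so $s$ is neutral.

**Proposition 5.3.** *The point $c$ is obstructed over $k_{v_1}$, and neutral over $k_v$ for all $v\ne v_1,v_2,v_3$. It is neutral over every completion of $k'$.*

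*Proof.* The surface $Y_c$ has the rational point $P$. Where $\psi$ is trivial, $\beta_c$ is zero. This covers the completions of $k'$, the places of $T_0$, and the archimedean places, which are complex. At the other places $v\neq v_1,v_2,v_3$, the twist is unramified and Lemma 2.2(i) applies.

A point of $Y_c(k_{v_1})$ is a $G$-equivariant $k'_{v_1}$-point of $S$. The extension is totally ramified, so the reduction of this point is fixed by $G$. It is therefore the reduction of $P$ or of $Q$, and $t\equiv1$ or $t\equiv q$ modulo $v_1$. The value of $\alpha$ is accordingly
$$2(\psi,q)\qquad\text{or}\qquad3(\psi,q).$$
By the choice of $v_1$, the unit $q$ generates the multiplicative group of the residue field modulo sixth powers. So $(\psi,q)$ has order six, and neither value is zero. ∎

## 6. Moving a point on a curve

In this section $F$ is a $p$-adic field with ring of integers $\mathcal O$ and residue field $\kappa$. Let $C$ be a smooth geometrically irreducible affine curve over $F$, with a point $c\in C(F)$. Let $\overline C$ be its smooth compactification, and let $\partial=\overline C\setminus C$ with the reduced structure.

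For divisors on $C$, write $D\approx D'$ if $D-D'=\operatorname{div}f$ for a rational function $f$ with $f|_\partial=1$. Equivalently, $D-D'$ has degree zero and trivial class in the generalized Jacobian $J$ of $(\overline C,\partial)$. For $s\in C(L)$, with $L/F$ finite, write $\operatorname{Nm}s$ for its pushforward, a divisor of degree $[L:F]$ on $C$.

**Lemma 6.1.** *Let $L/F$ be finite and let $\Omega\subset C(L)$ be an open neighbourhood of $c$. There are an open subgroup $J_0\subset J(F)$ and an integer $j_0$ with the following property. For every $\xi\in J_0$, every $j\ge j_0$ and every dense open $\Omega'\subset\Omega$, there are $s_1,\dots,s_j\in\Omega'$ such that $\sum\operatorname{Nm}s_i$ is reduced and*
$$\Big[\sum\operatorname{Nm}s_i-j[L:F]\,c\Big]=\xi.$$

*Proof.* Let $a_j:\Omega^j\to J(F)$ be the map given by the left side. Shrink $\Omega$ so that the image of $a_1$ lies in a compact open subgroup. Since $a_1(c)=0$, the images of the $a_j$ increase with $j$.

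For $g=\max(1,\dim J)$, the map $a_g$ comes from a dominant morphism $(\operatorname{Res}_{L/F}C_L)^g\to J$. So it is a submersion at some point, and its image contains a coset of an open subgroup. Adding this coset to itself, we see that the image of some $a_j$ contains the subgroup. A submonoid of a finite group is a group, so the images stabilize at an open subgroup $J_0$, say for $j\geq j_1$.

Let $j\ge j_1+3g$. Choose a point of $a_j^{-1}(\xi)$ whose first $3g$ coordinates form three blocks, at each of which $a_g$ is a submersion. Near this point the fibre is a manifold. Its projection to any two coordinates is a submersion, because some block avoids both. Each condition we must avoid is closed and nowhere dense, and involves at most two coordinates. So we can avoid them all. ∎

**Lemma 6.2.** *Let $\mathcal C$ be a smooth affine curve over $\mathcal O$ whose generic fibre is open in $C$ and whose special fibre $\Gamma$ is irreducible. Suppose $c\in\mathcal C(\mathcal O)$, with reduction $\bar c$. Let $\Phi\to\Gamma$ be a finite étale cover of degree $n$, split over $\bar c$, whose monodromy contains a long cycle.*

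*Then there is a reduced effective divisor $D\approx mc$, disjoint from $c$, with $m\equiv1\pmod 6$ and with the following property. Each point of $D$ has unramified residue field $L$, extends to $\mathcal C(\mathcal O_L)$, and reduces to a point at which the Frobenius of $L$ acts on $\Phi$ as a long cycle.*

*Proof.* Embed $\mathcal C$ as an open subscheme of a regular projective model $\overline{\mathcal C}$. Let $\mathcal Z$ be the closure of $\partial$; it is disjoint from $\mathcal C$. Let $\overline\Gamma$ be the smooth compactification of $\Gamma$, and put $R=\mathcal O(\overline\Gamma\setminus\{\bar c\})$. Let $R_m\subset R$ be the space of functions with a pole of order at most $m$. Let $I_m\subset R_m$ be the image of $H^0(\overline{\mathcal C},\mathcal O(mc-\mathcal Z))$, and put $I=\bigcup I_m$.

*Which functions lift.* The maps
$$H^1(\mathcal O((m-1)c-\mathcal Z))\to H^1(\mathcal O(mc-\mathcal Z))$$
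are surjections of finitely generated $\mathcal O$-modules, so they are isomorphisms for large $m$. For such $m$, the bundle $\mathcal O(mc-\mathcal Z)$ has a section that generates it along $c$. This has two consequences.

First, $I$ has finite codimension in $R$. Second, $I\cap R_m=I_m$ for large $m$. Indeed, if an element of $R_m$ has a lift with a pole of higher order, the leading coefficient of that lift is divisible by a uniformizer. The leading term can then be removed without changing the reduction.

The infinite-dimensional ring $\kappa+I$ acts on the finite-dimensional space $R/I$. So there is a nonzero $h\in R$ with $hR\subset I$.

*Choice of a function on $\Gamma$.* Choose a modulus $\mathfrak m$ on $\overline\Gamma$, prime to $\bar c$, which dominates the zero divisor of $h$ and contains $\overline\Gamma\setminus\Gamma$. The ray divisor class group modulo $\mathfrak m$, divided by the class of $6\bar c$, is finite. Take the compositum of the corresponding class field with the splitting field of $\Phi$.

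In the Galois group of this compositum, let $\phi$ be a Frobenius element at $\bar c$, and let $\gamma$ act on $\Phi$ as a long cycle. Since $\phi$ acts trivially on $\Phi$, both $\phi\gamma$ and $\gamma^{-1}$ act as long cycles. By Chebotarev's theorem, they are Frobenius elements of distinct closed points $\mathfrak q_1,\mathfrak q_2\in\Gamma$ of arbitrarily large degree. Their product is $\phi$, so class field theory gives
$$\mathfrak q_1+\mathfrak q_2-m\bar c=\operatorname{div}\bar f,\qquad\bar f\equiv1\pmod{\mathfrak m},\qquad m\equiv1\pmod6 .$$

Now $\bar f-1\in hR\cap R_m\subset I_m$. So $\bar f$ lifts to a section $f$ of $\mathcal O(mc)$ with $f|_\partial=1$. By Hensel's lemma, $f$ has simple unramified zeros lifting $\mathfrak q_1$ and $\mathfrak q_2$, of the same degrees. These degrees sum to $m$, so there are no other zeros. Take $D$ to be the zero divisor of $f$. ∎

## 7. A local condition that forces density

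The lattice $N$ has no $(-2)$-vectors. So on a very general fibre of $\mathcal X_V$, both $e$ and $e'$ define genus one fibrations. Let $V^\circ\subset V$ be a dense open set over which this holds and over which the two fibres $E_1,E_2$ through $x$ are smooth. Take $x$ as their origin and put
$$\tau_i=[H|_{E_i}]-(H\cdot E_i)[x]\in\operatorname{Pic}^0(E_i)=E_i .$$
The section $\tau_i$ is not torsion over $V^\circ$, as one sees by moving $x$ along $E_i$.

Over a fixed $p$-adic field, the order of the torsion subgroup of an elliptic curve is bounded as long as its $j$-invariant is bounded. Consider a section of a family of elliptic curves over a smooth irreducible $p$-adic variety. It follows that the rational points where this section has infinite order form an open set, which is dense if the section is not torsion.

Fix a finite place $w\ne v_1,v_2,v_3$. Let $\mathcal D\subset V^\circ(k_w)$ be the nonempty open set where $\tau_1$ and $\tau_2$ both have infinite order.

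**Lemma 7.1.** *Let $k\subset K\subset k_w$ and $s\in V(K)\cap\mathcal D$. Then $X_s(K)$ is Zariski dense.*

*Proof.* The multiples of $\tau_1$ are distinct $K$-points of $E_1$, and they accumulate $w$-adically at $x$. At each such point $x'$ close enough to $x$, the class $\tau_2$ formed at $x'$ still has infinite order. So the fibre of the second fibration through $x'$ has infinitely many $K$-points. Each such fibre meets $E_1$ in at most six points, so infinitely many distinct fibres arise. ∎

## 8. Proof of the theorem

**Step 1. Models at $v_2$ and $v_3$.** Fix $\ell$ and put $F=k_{v_\ell}$. Let $F'/F$ be the completion of $k'$, which is totally ramified with group $G_\ell$. Following Edixhoven [E], put
$$\mathcal V_\ell=\big(\operatorname{Res}_{\mathcal O_{F'}/\mathcal O_F}\,\mathcal U_{\mathcal O_{F'}}\big)^{G_\ell}.$$
Weil restriction preserves smoothness, and so does taking fixed points under a group of invertible order. So $\mathcal V_\ell$ is a smooth affine model of $V_F$. It contains $\mathcal U^{G_\ell}_{\mathcal O_F}$, and hence $\mathcal C_{\ell,\mathcal O_F}$, as a closed subscheme.

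For $L/F$ unramified, a point of $\mathcal V_\ell(\mathcal O_L)$ is an equivariant map $\operatorname{Spec}\mathcal O_{LF'}\to\mathcal U$. Pulling back $\mathcal Y$ and applying Lemma 2.2(ii) gives the following.

> $(*)$ If $s\in\mathcal V_\ell(\mathcal O_L)$ reduces to a point of $\mathcal C_\ell$ at which the Frobenius of $L$ acts on $\Phi_\ell$ as a long cycle, then $s$ is neutral.

**Step 2. A global curve.** Let $d=\dim V$. For each $\ell$, choose $d-1$ functions in the ideal of $\mathcal C_\ell$ in $\mathcal V_\ell$ that generate this ideal at the reduction of $c$. At $w$, choose $d-1$ functions on $V_{k_w}$ that vanish at $c$ and at some point of $\mathcal D$, with independent differentials at the latter point.

By weak approximation and (B), there are $g_1,\dots,g_{d-1}\in\mathcal O(V)$ that approximate all three tuples and cut out a smooth geometrically irreducible curve $C$ through $c$. If the approximation is close enough, the following hold.

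* At $v_\ell$, the $g_i$ are regular on $\mathcal V_\ell$ and have the same reductions as the chosen functions. Near the reduction of $c$, they therefore cut out a smooth relative curve whose special fibre is open in that of $\mathcal C_\ell$.
* The curve $C$ meets $\mathcal D$. So $\tau_1$ and $\tau_2$ are not torsion on $C$, and $\mathcal D\cap C(k_w)$ is open and dense in $C(k_w)$.

By the first property, Lemma 6.2 and $(*)$, there is a reduced effective divisor
$$D^{(\ell)}\approx m_\ell\,c\quad\text{on }C_{k_{v_\ell}},\qquad m_\ell\equiv1\pmod6,$$
which is disjoint from $c$ and all of whose points are neutral over their residue fields.

**Step 3. Local divisors.** Let $\partial=\overline C\setminus C$. Choose a finite set $T$ of finite places that contains $v_1,v_2,v_3,w$ and all places of residue characteristic less than $23$. Enlarge it so that, over $\mathcal O_{k,T}$,

* $\overline C$ has a smooth projective model $\overline{\mathcal C}$ in which the closures of $c$ and $\partial$ are disjoint;
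* over the complement $\mathcal C$ of the closure of $\partial$, the family $\mathcal Y_V|_C$ extends to a smooth projective family of K3 surfaces, and $\beta$ extends to its total space.

Every integral local point of $\mathcal C$ above a finite place outside $T$ is neutral. Indeed, $\beta$ vanishes on the local points of the fibre because $\operatorname{Br}(\mathcal O_L)=0$. Such points exist by Hensel's lemma, since a K3 surface over $\mathbb F_r$ has at least $r^2-22r+1$ rational points.

For all sufficiently large $m\equiv1\pmod 6$ and each $v\in T$, we now construct a reduced effective divisor $D_v\approx mc$ on $C_{k_v}$, disjoint from $c$. In each case we apply Lemma 6.1 to a neutral neighbourhood of $c$ supplied by Proposition 5.3.

* For $v\ne v_1,v_2,v_3$, take $L=k_v$, $j=m$ and $\xi=0$. All points of $D_v$ are neutral. For $v=w$, choose them all in $\mathcal D$.
* For $v=v_\ell$, let $L$ be the completion of $k'$, which has degree $\ell$. Take $j=(m-m_\ell)/\ell$ and $\xi=0$, avoiding the support of $D^{(\ell)}$, and then add $D^{(\ell)}$. All points of $D_v$ are neutral.
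* For $v=v_1$, let $L$ be the completion of $k'$, which has degree six. Choose $s_*\ne c$ in $C(k_{v_1})$ so close to $c$ that it is obstructed and $[c-s_*]\in J_0$. Take $j=(m-1)/6$ and $\xi=[c-s_*]$, avoiding $s_*$, and then add $s_*$. Exactly one point of $D_{v_1}$ is obstructed, and the others are neutral.

**Step 4. A global divisor.** Fix such an $m$. Write $D_v-mc=\operatorname{div}f_v$ with $f_v|_\partial=1$. The $\mathcal O_{k,T}$-module $H^0(\overline{\mathcal C},\mathcal O(mc-\partial))$ spans $H^0(\overline C,\mathcal O(mc-\partial))$. By strong approximation, with no condition at the archimedean places, there is a function
$$f\in1+H^0(\overline{\mathcal C},\mathcal O(mc-\partial))$$
arbitrarily close to $f_v$ for all $v\in T$.

Let $D$ be its zero divisor on $\overline C$. As $f=1$ on the closure of $\partial$, the points of $D$ are $T$-integral points of $\mathcal C$. They are therefore neutral above every finite place outside $T$. For $v\in T$, the zeros of $f_v$ are simple. So the points of $D_{k_v}$ correspond bijectively to those of $D_v$, with the same residue fields, and lie arbitrarily close to them. They thus satisfy the open conditions imposed in Step 3.

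Let $s$ be the closed point of $D$ that lies under the unique obstructed point of $D_{k_{v_1}}$. Put
$$K=k(s),\qquad X=X_s,\qquad Y=Y_s .$$

**Step 5. Conclusion.** The point $s$ is obstructed at exactly one place of $K$. It is neutral at all other places, including the archimedean ones, which are complex. So $Y$ has points everywhere locally, and every adelic point $(y_v)$ satisfies
$$\sum_v\operatorname{inv}_v\beta(y_v)\ne0 .$$
Global reciprocity gives $Y(K)=\varnothing$. The cycles $z_s$ and $c_2(Y)$ have the coprime degrees $11$ and $24$, so $Y$ has a zero-cycle of degree one. This proves (3) and (4).

The universal sheaf $\mathcal E_s$ is defined over $K$, so (M) gives (1). Finally, there is an embedding $K\hookrightarrow k_w$ that takes $s$ into $\mathcal D$, so Lemma 7.1 gives (2). ∎
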